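\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{MCorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ANdim}{\dim_{\mathrm{AN}}}
\newcommand{\N}{\mathbb N}

\title{The sharp bound on the Assouad--Nagata dimension of systolic complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $n$-dimensional systolic complex has Assouad--Nagata dimension at most $n$. This bound is attained for every $n$. For systolic complexes with almost flat intervals we lower the bound $676$ of Blufstein, Chepoi, Gui, and Osajda to the optimal value $2$. It follows that all systolic groups have finite asymptotic dimension and Yu's Property~A, and that tame simply connected graphical $C(3)$--$T(6)$ complexes have Assouad--Nagata dimension at most $2$. The proof applies to quadric complexes too. In particular, finitely presented graphical $C(6)$ groups and finitely presented classical $C(4)$--$T(4)$ groups have finite Assouad--Nagata dimension.
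\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Gromov's \emph{asymptotic dimension} \cite{Gr} measures how much the members of a uniformly bounded cover of a metric space must overlap at large scales. Asking in addition that their diameters be linear in the scale leads to the \emph{Assouad--Nagata dimension} \cite{As,LS}, denoted $\ANdim$. Finiteness of the asymptotic dimension is known for hyperbolic groups (see \cite{BD}) and for finite-dimensional CAT(0) cube complexes \cite{Wr}, but has remained open for several other forms of nonpositive curvature.

One of them is simplicial nonpositive curvature. A \emph{systolic complex} is a flag simplicial complex whose $1$-skeleton is \emph{bridged}, meaning that it has no isometric cycle of length greater than $3$. These graphs go back to \cite{SC,FJ}, and the complexes to \cite{Ch00,JS,Hag}. Groups acting properly and cocompactly on such complexes are called \emph{systolic}.

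The closest earlier results are due to Blufstein, Chepoi, Gui, and Osajda. In \cite{BCGO1} they prove Property~A for uniformly locally finite systolic complexes that are \emph{fit}, that is, in which the levels of intervals are uniformly quasi-isometric to segments. In \cite{BCGO2} they consider complexes with \emph{almost flat intervals}, in which the levels are paths. They prove that $\ANdim X\le 676$ for these, and that $\ANdim X\le 338$ for $2$-dimensional systolic complexes. They ask whether the right bound for $2$-dimensional systolic complexes and for tame $C(3)$--$T(6)$ complexes is $2$, and whether all systolic groups have finite dimension \cite[Questions 5.4 and 5.5]{BCGO2}. We answer both questions affirmatively.

\begin{mtheorem}
Let $X$ be a systolic complex and let $\kappa\ge 1$ be an integer. Suppose that, for some vertex $o$, every vertex of $X$ has at most $\kappa$ neighbours closer to $o$. Then $\ANdim X\le\kappa$. In particular:
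\begin{enumerate}
\item $\ANdim X\le \dim X$ for every systolic complex $X$;
\item $\ANdim X\le 2$ for every systolic complex $X$ with almost flat intervals.
\end{enumerate}
\end{mtheorem}

Local finiteness is not assumed. The bound (1) is attained in every dimension, and (2) is attained as well; see Remark~\ref{r:sharp}.

\begin{MCorollary}\label{c:groups}
Every systolic group has finite Assouad--Nagata dimension, and hence finite asymptotic dimension and Property~A. This includes all groups with a finite graphical $C(6)$ presentation and all Artin groups of large type.
\end{MCorollary}

For the Artin groups that are of both large and hyperbolic type, finiteness of the asymptotic dimension was proved in \cite{HMS}. For finitely generated $C'(1/6)$ groups, Sledd \cite{Sl} proved that $\ANdim\le 2$.

The next corollary replaces the constants $676$ and $338$ in \cite[Corollaries 1--3]{BCGO2} by $2$. We use the small cancellation terminology of that paper.

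\begin{MCorollary}\label{c:c3t6}
The Assouad--Nagata dimension is at most $2$ for tame simply connected graphical $C(3)$--$T(6)$ complexes, for simply connected classical $C(3)$--$T(6)$ complexes, and for groups given by graphical $C(3)$--$T(6)$ presentations with finitely many generators.
\end{MCorollary}

The Main Theorem is a special case of Theorem~\ref{t:wm}, on weakly modular graphs. That theorem also covers the weakly systolic complexes of \cite{CO} and the quadric complexes of Hoda \cite{Ho}.

\begin{MCorollary}\label{c:quadric}
Every group acting properly and cocompactly on a quadric complex has finite Assouad--Nagata dimension. This includes all groups with a finite classical $C(4)$--$T(4)$ presentation.
\end{MCorollary}

Corollaries~\ref{c:groups} and~\ref{c:quadric} settle \cite[Question 5.2]{BCGO2} for finite presentations, and the $C(6)$ case of \cite[Question 5.3]{BCGO2}.

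As in \cite{SW,ANWZ,BCGO1,BCGO2}, we fix a base vertex and move points towards it along a version of normal paths \cite{NR,JS}. The proof in \cite{BCGO2} then counts points of a net in an interval. No such count is available in general, because levels may branch like trees. We count \emph{diamonds} instead: these are intervals having a level that is not a clique. In Section~\ref{s:thin} we show that, where there are few diamonds, moving towards the base squeezes a ball in a sphere into a clique with at most $\kappa$ vertices. In Section~\ref{s:height} we construct a height function that cuts each sphere into regions with few diamonds. Its superlevel sets are convex in levels, so the cuts run along cliques with at most $\kappa-1$ vertices. In Section~\ref{s:general} we glue the regions together. This yields covers of multiplicity $\kappa$ for spheres and $\kappa+1$ for $X$. The passage from spheres to the whole space is the familiar layering argument; compare \cite{BDLM,FP,BBE}.

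\section{Preliminaries}\label{s:prelim}

\subsection{Assouad--Nagata dimension}
Graphs are identified with their vertex sets and carry the path metric. Complexes are connected and carry the metric of their $1$-skeleta. The closed ball of radius $r$ about $x$ is $B_r(x)$, and $\N=\{0,1,2,\dots\}$.

\begin{definition}
A connected graph $G$ satisfies $\ANdim G\le N$ if there is a constant $C$ with the following property. For every integer $r\ge1$, there is a cover of $G$ by sets of diameter at most $Cr$ such that each ball of radius $r$ meets at most $N+1$ of them.
\end{definition}

This dimension bounds the asymptotic dimension from above, and it is monotone under quasi-isometric embeddings of connected graphs. We say that a map $c$ from a subset of $G$ to $G$ \emph{moves points by at most $D$} if $d(x,c(x))\le D$ for all $x$ in its domain. The fibres of such a map have diameter at most $2D$. So $\ANdim G\le N$ as soon as, for each $r$, some map $G\to G$ moves points by at most $Cr$ and takes at most $N+1$ values on each ball of radius $r$.

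\subsection{Systolic complexes, quadric complexes, and weak modularity}
The \emph{interval} $I(z,x)$ is the set of vertices on geodesics from $z$ to $x$. Its \emph{levels} are its intersections with spheres about $z$. A connected graph is \emph{weakly modular} if the following holds for every vertex $z$ and any distinct vertices $p,q$ with $d(z,p)=d(z,q)=k$:
\begin{itemize}
\item[(W)] if $p$ and $q$ are adjacent, or have a common neighbour at distance $k+1$ from $z$, then they have a common neighbour at distance $k-1$ from $z$.
\end{itemize}
This is the conjunction of the usual triangle and quadrangle conditions.

A weakly modular graph without induced $4$-cycles is \emph{weakly bridged}. Bridged graphs are weakly bridged \cite{Ch89,Ch00}, and weakly bridged graphs are the $1$-skeleta of weakly systolic complexes \cite{CO}. The $1$-skeleta of \emph{quadric} complexes are the connected graphs all of whose isometric cycles have length $4$ \cite{Ho}. These graphs are bipartite and weakly modular \cite{Ba}.

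By a \emph{hexagon} we mean a $6$-cycle $(z,b,p,x,q,b')$ such that $d(z,x)=3$, the vertex $b$ is not adjacent to $q$, and $b'$ is not adjacent to $p$.

\begin{lemma}\label{l:examples}
In a weakly bridged graph, the neighbours of $x$ closer to $z$ are pairwise adjacent, for all $x$ and $z$. Weakly bridged graphs and $1$-skeleta of quadric complexes contain no hexagons.
\end{lemma}

\begin{proof}
Two nonadjacent neighbours of $x$ closer to $z$ would, by (W), lie on an induced $4$-cycle. This proves the first claim. It follows that for a hexagon in a weakly bridged graph, $p$ is adjacent to $q$ and $b$ to $b'$. Then $(b,p,q,b')$ is an induced $4$-cycle, which is impossible. In a bipartite graph a hexagon satisfies $d(b,q)=d(b',p)=3$ by parity, so it is an isometric $6$-cycle.
\end{proof}

\begin{theorem}\label{t:wm}
Let $G$ be a weakly modular graph without hexagons, and let $\kappa\ge1$. Suppose that, for some vertex $o$, every vertex has at most $\kappa$ neighbours closer to $o$. Then $\ANdim G\le\kappa$.
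\end{theorem}

\subsection{Intervals and their levels}\label{s:levels}
It is convenient to keep only the order of betweenness with respect to $o$.

A \emph{graded poset} is a poset $(V,\le)$ with a least element $o$ and a rank function $|\cdot|\colon V\to\N$, such that $|o|=0$ and any $p<x$ are joined by an increasing chain along which the rank grows by $1$ at each step. If $b<p$ and $|p|=|b|+1$, then $b$ is a \emph{parent} of $p$ and $p$ is a \emph{child} of $b$. The \emph{Hasse graph} joins each element to its parents. We write
\[
S_t=\{p:|p|=t\},\qquad [z,x]=\{p:z\le p\le x\},\qquad L_t(z,x)=[z,x]\cap S_t ,
\]
and call these sets \emph{spheres}, \emph{intervals}, and \emph{levels}. Consider two conditions, of modularity and of absence of hexagons.
\begin{itemize}
\item[(M)] Two distinct elements of an interval have a common parent in that interval if and only if they have a common child in it.
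\item[(H)] There are no elements $p,q$ with a common child and $b,b'$ with a common parent such that $b$ is a parent of $p$ but not of $q$, and $b'$ is a parent of $q$ but not of $p$.
\end{itemize}

\begin{theorem}\label{t:poset}
Let $V$ be a graded poset satisfying \textup{(M)} and \textup{(H)}, in which every element has at most $\kappa\ge 1$ parents. Then the Hasse graph of $V$ has Assouad--Nagata dimension at most $\kappa$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:wm} from Theorem~\ref{t:poset}]
Put $|x|=d_G(o,x)$, and write $p\le x$ if $p\in I(o,x)$. The parents of $x$ are its neighbours closer to $o$, and $[z,x]=I(z,x)$ whenever $z\le x$. Condition (M) for $[z,x]$ follows from (W), applied with respect to $z$ and with respect to $x$. A failure of (H) would give a hexagon. An edge of $G$ that is not in the Hasse graph joins two vertices of equal rank, and these have a common parent by (W). Hence the two graph metrics differ by a factor of at most $2$.
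\end{proof}

From now until the end of the proof of Theorem~\ref{t:poset}, the poset $V$ is as in that theorem, and $d$ is the metric of its Hasse graph. All intervals are finite. We also fix an auxiliary linear order on $V$, which lets us speak of the \emph{first} element of a nonempty finite set.

Write $p\sim q$ if $p\neq q$ and $p,q$ have a common child. Write $p\simeq q$ if $p\sim q$ or $p=q$. This makes each sphere into a graph. For subsets of a sphere, the words \emph{adjacent}, \emph{clique}, \emph{path}, and \emph{connected} refer to $\sim$.

Suppose that $p\sim q$ and $z\le p,q$. Applying (M) between $z$ and a common child, we see that $p$ and $q$ have a common parent $\ge z$. Therefore, for distinct $p,q$ in an interval $I$,
\begin{equation}\label{e:M}
p\sim q\iff \text{$p,q$ have a common parent in $I$}\iff\text{$p,q$ have a common child in $I$}.
\end{equation}
Likewise, (H) gives:
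\begin{equation}\label{e:H}
\begin{gathered}
\text{if $p\sim q$, $b$ is a parent of $p$ but not of $q$,}\\
\text{and $b'$ is a parent of $q$ but not of $p$, then $b\not\simeq b'$.}
\end{gathered}
\end{equation}
An interval with its order reversed is again a finite graded poset satisfying (M) and (H), and by \eqref{e:M} it has the same relation $\sim$. So every statement about an interval that does not involve the value of $\kappa$ has a \emph{dual}.

For systolic complexes the next lemma is the projection lemma of \cite{JS}.

\begin{lemma}\label{l:clique}
A nonempty clique in $L_t(z,x)$ has a common parent in $[z,x]$ if $t>|z|$, and a common child in $[z,x]$ if $t<|x|$. In particular, it has at most $\kappa$ elements.
\end{lemma}

\begin{proof}
We find a common parent by induction on the size of the clique $K$. The case $|K|\le2$ follows from \eqref{e:M}. Otherwise choose distinct $p,q\in K$. Let $b,b'\in[z,x]$ be common parents of $K\setminus\{q\}$ and $K\setminus\{p\}$, respectively. Both are parents of a third element of $K$, so $b\simeq b'$. By \eqref{e:H}, one of them is a parent of all of $K$. The statement about children is dual, and it gives $|K|\le\kappa$.
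\end{proof}

A walk $p_0\sim p_1\sim\dots\sim p_l$ is \emph{taut} if $p_{i-1}\not\simeq p_{i+1}$ for $0<i<l$.

\begin{lemma}\label{l:descent}
Let $p_0,\dots,p_l$, with $l\geq 1$, be a taut walk in a level of an interval $I$. For $1\le i\le l$, let $b_i\in I$ be a common parent of $p_{i-1}$ and $p_i$. Then $b_1,\dots,b_l$ is a taut walk. It remains taut if we prepend a parent $b_0\in I$ of $p_0$ that is not a parent of $p_1$, or append a parent $b_{l+1}\in I$ of $p_l$ that is not a parent of $p_{l-1}$, or both.
\end{lemma}

\begin{proof}
By \eqref{e:M} and tautness, $b_i$ is a parent of neither $p_{i-2}$ nor $p_{i+1}$, whenever these exist. For $b_0$ and $b_{l+1}$ this holds by assumption. So $b_i$ and $b_{i+1}$ are distinct parents of $p_i$, and $b_i\sim b_{i+1}$. Applying \eqref{e:H} to $p_{i-1}\sim p_i$ gives $b_{i-1}\not\simeq b_{i+1}$.
\end{proof}

A subset of a level is \emph{convex} if it contains every induced path of that level whose two ends it contains. For systolic complexes, chordality of levels is due to Osajda and Przytycki \cite{OPrz}; see also \cite{BCGO1}.

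\begin{lemma}\label{l:chordal}
Levels of intervals are chordal, that is, they have no induced cycles of length at least $4$. The taut walks in a level are exactly its induced paths. If $z\le x$, then $L_t(z,x)$ is convex in $L_t(o,x)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:descent} and induction on $t$, a taut walk in a level of rank $t$ has length at most $t$. An induced cycle of length at least $4$ would carry arbitrarily long taut walks, so levels are chordal. Induced paths are clearly taut. If a taut walk is not an induced path, choose $i,k$ with $p_i\simeq p_k$ and $k-i\ge2$ minimal. Then $k-i\ge 3$, and minimality shows that $p_i,\dots,p_k$ is an induced cycle, a contradiction.

We prove convexity by induction on $t$, the case $t\le|z|$ being trivial. Let $p_0,\dots,p_l$, with $l\ge2$, be an induced path in $L_t(o,x)$ with $p_0,p_l\ge z$. Choose parents $b\ge z$ of $p_0$ and $b'\ge z$ of $p_l$. Apply Lemma~\ref{l:descent}, taking $b_1=b$ if $b$ is a parent of $p_1$ and $b_0=b$ otherwise, and treating $b'$ in the same way. We obtain an induced path from $b$ to $b'$ that contains $b_1,\dots,b_l$. By induction all $b_i\ge z$, and hence all $p_i\ge z$.
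\end{proof}

\subsection{Diamonds}

\begin{definition}
We write $z\ll p$, and call $[z,p]$ a \emph{diamond}, if $z\le p$ and some level of $[z,p]$ is not a clique. For $z\le p$, let $w(z,p)$ be the largest $m$ for which there is a chain $z\le a_0\ll a_1\ll\dots\ll a_m\le p$.
\end{definition}

In the triangulated plane, an interval is a diamond when it contains a lozenge with sides of length $2$. Note that $z'\le z\ll p\le p'$ implies $z'\ll p'$, and that $z\ll p$ implies $|p|\ge|z|+2$.

\begin{lemma}\label{l:absorb}
Let $z\ll p\le x$.
\begin{enumerate}[(a)]
\item Every parent $b$ of $p$ satisfies $z\le b$.
\item Every child $c\le x$ of $z$ satisfies $c\le p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $z\not\le b$. For $t=|p|-1,\dots,|z|$ we find $b_t\in L_t(o,p)$ such that $z\not\le b_t$ and $L_t(z,p)\cup\{b_t\}$ is a clique. This contradicts $z\ll p$.

Start with $b_{|p|-1}=b$. Given $b_t$ with $t>|z|$, let $b_{t-1}$ be a common parent of the clique $L_t(z,p)\cup\{b_t\}$. Then $z\not\le b_{t-1}$. Each element of $L_{t-1}(z,p)$ has a child in $L_t(z,p)$, so it is adjacent to $b_{t-1}$. If two elements of $L_{t-1}(z,p)$ were nonadjacent, convexity (Lemma~\ref{l:chordal}) would give $z\le b_{t-1}$. So $L_{t-1}(z,p)\cup\{b_{t-1}\}$ is a clique.

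(b) This is (a) for the interval $[z,x]$ with its order reversed.
\end{proof}

\begin{lemma}\label{l:convex}
For all $z$, $x$, and $t$, the set $\{p\in L_t(o,x):z\ll p\}$ is convex in $L_t(o,x)$.
\end{lemma}

\begin{proof}
Let $p_0,\dots,p_l$, with $l\ge2$, be an induced path with $z\ll p_0$ and $z\ll p_l$. By Lemma~\ref{l:chordal} it lies in $[z,x]$, and below all parents are taken in $[z,x]$. By induction on $l$, it suffices to find one interior vertex $p_i$ with $z\ll p_i$.

If every parent of $p_0$ is a parent of $p_1$, then $[z,p_0]\setminus\{p_0\}\subseteq[z,p_1]$, so $z\ll p_1$. The same argument applies at the other end. In the remaining case, Lemma~\ref{l:descent} gives a taut walk $b_0,b_1,\dots,b_{l+1}$ in which $b_1$ and $b_2$ are parents of $p_1$. Apply the lemma again, to $b_0,b_1,b_2,b_3$. We get a parent of $b_1$ and a parent of $b_2$ that are distinct and nonadjacent. Both lie in $[z,p_1]$, so $z\ll p_1$.
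\end{proof}

\section{The thin case}\label{s:thin}

In this section we treat subsets of a sphere that are separated from some element $z$ by few diamonds.

Fix $z\in V$ and let $p\ge z$. If $|p|\ge|z|+2$, the parents of $p$ in $[z,p]$ form a clique, and we let $v_z(p)$ be its first common parent in $[z,p]$. If $|p|\le|z|+1$, put $v_z(p)=z$. Thus $z\le v_z(p)\le p$ and $d(p,v_z(p))\le2$. Elements of equal rank have images of equal rank.

The map $v_z$ is a vertex-valued version of two steps along a normal clique path. Part (b) below is the analogue of the convergence of normal clique paths to intervals proved in \cite{BCGO1}.

\begin{lemma}\label{l:flow}
Let all the elements below be $\ge z$.
\begin{enumerate}[(a)]
\item If $p\simeq q$, then $v_z(p)\simeq v_z(q)$ and $v_z(q)\le p$.
\item If $p_0\simeq p_1\simeq\dots\simeq p_l$, then $v_z^i(p_l)\le p_0$ for all $i\ge l$.
\end{enumerate}
\end{lemma}

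\begin{proof}
(a) We may assume that $|p|\ge|z|+2$. Then $p$ and $q$ have a common parent $b\ge z$, and both $v_z(p)$ and $v_z(q)$ are parents of $b$.

(b) By (a) we have $v_z^{j-1}(p_{j-1})\simeq v_z^{j-1}(p_j)$, and hence $v_z^j(p_j)\le v_z^{j-1}(p_{j-1})$, for $1\le j\le l$. So $v_z^i(p_l)\le v_z^l(p_l)\le p_0$.
\end{proof}

\begin{proposition}\label{p:thin}
Let $A$ be a subset of a sphere, any two of whose elements are joined by a path of length at most $l$ in $A$. Suppose that $z\le p$ and $w(z,p)<m$ for all $p\in A$. Then $v_z^{4(l+m)}(A)$ has at most $\kappa$ elements.
\end{proposition}

\begin{proof}
Write $v=v_z$ and $T=4(l+m)$. By Lemma~\ref{l:flow}(b), the set $v^T(A)$ lies in a level of $[z,p]$, for any $p\in A$. By Lemma~\ref{l:clique} it suffices to show that it is a clique.

Suppose that $v^T(p)\not\simeq v^T(q)$ for some $p,q\in A$. Let $\delta_i$ be the length of a shortest path from $v^i(p)$ to $v^i(q)$ through elements $\ge z$. By Lemma~\ref{l:flow}(a),
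\[
l\ge\delta_0\ge\delta_1\ge\dots\ge\delta_T\ge2 .
\]
Hence $\delta_{4i}=\delta_{4i+4}$ for at least $m$ indices $i\in\{0,\dots,l+m-1\}$.

Fix such an $i$, and let $p_0=v^{4i}(p),p_1,p_2$ be the initial vertices of a path realizing $\delta_{4i}$. The image of this path under $v^2$ is again a shortest path, so $v^2(p_0)\not\simeq v^2(p_2)$. By Lemma~\ref{l:flow}(b), both of these elements are $\le p_0$. By the same lemma, applied to $v^2(p_2),v^2(p_1),v^2(p_0)$, both are $\ge v^4(p_0)$. Thus $v^{4i+4}(p)\ll v^{4i}(p)$.

The sequence $v^i(p)$ is decreasing, so these diamonds form a chain. Therefore $w(z,p)\ge m$, a contradiction.
\end{proof}

\section{A height function}\label{s:height}

The following proposition cuts every sphere into regions to which Proposition~\ref{p:thin} applies.

\begin{proposition}\label{p:height}
There are a function $h\colon V\to\N$ and, for each $k\in\mathbb Z$, a map $z_k\colon\{p:h(p)>k\}\to V$ with $z_k(p)\le p$, such that:
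\begin{enumerate}[(a)]
\item if $p\sim q$, then $|h(p)-h(q)|\le1$, and $z_k(p)=z_k(q)$ whenever $h(p),h(q)>k$;
\item the set $\{p\in L_t(o,x):h(p)>k\}$ is convex in $L_t(o,x)$, for all $x$, $t$, and $k$;
\item if $h(p)>k$, then $w(z_k(p),p)\le11\,(h(p)-k)$.
\end{enumerate}
\end{proposition}

The function $h$ will count diamonds along a canonical chain. The \emph{axis} of $x\in V$ is the chain $y_0(x)<y_1(x)<\cdots$ in $[o,x]$, with $|y_i(x)|=2i\le|x|$, defined as follows. Put $y_0(x)=o$. If $2i+2\le|x|$, the children of $y_i(x)$ in $[o,x]$ form a clique, and $y_{i+1}(x)$ is the first common child of this clique in $[o,x]$.

The \emph{marks} of $x$ are chosen greedily on its axis. Put $z_0(x)=o$. If $z_k(x)$ is defined, let $z_{k+1}(x)$ be the lowest element $y$ of the axis with $z_k(x)\ll y$, provided there is one. Let $h(x)$ be the number of marks that are $\ll x$. The marks increase, so for $k\ge0$ we have
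\[
h(x)>k\iff z_k(x)\text{ is defined and }z_k(x)\ll x .
\]

A mark lying below a diamond does not change when the interval is enlarged:

\begin{lemma}\label{l:stable}
Let $p\le x$ and $k\geq 0$. Suppose that one of $z_k(p)$, $z_k(x)$ is defined and is $\ll p$. Then both are defined, and they are equal.
\end{lemma}

\begin{proof}
The marks up to a given element of an axis depend only on the axis up to that element. So it suffices to prove that if $y_i(p)\ll p$ or $y_i(x)\ll p$, then $y_j(p)=y_j(x)$ for all $j\le i$. We use induction on $i$, the case $i=0$ being trivial.

The hypothesis for $i$ implies the hypothesis for $i-1$. So the two axes agree up to $y=y_{i-1}(p)=y_{i-1}(x)$, and $y\ll p$. By Lemma~\ref{l:absorb}(b), $y$ has the same children in $[o,p]$ as in $[o,x]$. Let $K$ be the set of common children of these children in $[o,x]$. Then $y_i(x)$ is the first element of $K$, and $y_i(p)$ is the first element of $K\cap[o,p]$.

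By hypothesis, some $e\in K$ satisfies $e\ll p$. By \eqref{e:M}, any other element of $K$ has a common child with $e$ in $[o,x]$. That child is $\le p$ by Lemma~\ref{l:absorb}(b). Hence $K\subseteq[o,p]$, and $y_i(p)=y_i(x)$.
\end{proof}

Next we show that the axis meets diamonds at a rate comparable to the best possible one.

\begin{lemma}\label{l:progress}
Suppose that $z_k(x)$ is defined and $w(z_k(x),x)\ge11$. Then $z_{k+1}(x)$ is defined, and $w(z_{k+1}(x),x)\ge w(z_k(x),x)-11$.
\end{lemma}

\begin{proof}
Write $z=z_k(x)$ and $y_i=y_i(x)$. Choose a chain $z\le a_0\ll\dots\ll a_m\le x$ with $m=w(z,x)$. It suffices to find an element $y$ of the axis with $z\ll y\le a_{11}$.

Let $a,a'$ be neighbours in the Hasse graph of $[o,x]$. Whenever the terms are defined, we have
\begin{equation}\label{e:step}
a\le a_j\ \Longrightarrow\ a'\le a_{j+1},\qquad\qquad a\le y_i\ \Longrightarrow\ a'\le y_{i+1}.
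\end{equation}
Both implications are trivial if $a'$ is a parent of $a$, so let $a'$ be a child of $a$. The first one is then Lemma~\ref{l:absorb}(b), because $a\ll a_{j+1}$. We prove the second by induction on $|y_i|-|a|$. For $a=y_i$ it holds by the definition of $y_{i+1}$. Otherwise choose a child $c\le y_i$ of $a$. Either $a'=c$, or $a'$ and $c$ have a common child in $[o,x]$, which is $\le y_{i+1}$ by induction.

Let $t$ be least such that $L_t(z,x)$ is not a clique. Then $|z|+2\le t<|a_1|$. Choose $i$ with $2i\in\{t-2,t-1\}$. Since $z$ is on the axis, $y_i$ belongs to the clique $L=L_{2i}(z,x)$. The element $y_{i+4}$ is defined, because $|x|\ge|a_1|+20$.

In the Hasse graph of $[o,x]$, any two elements of $L$ are at distance at most $2$. So every element of $L_t(z,x)$ is at distance at most $4$ from $y_i$. By \eqref{e:step} we get $L_t(z,x)\subseteq[z,y_{i+4}]$, and therefore $z\ll y_{i+4}$. On the other hand, $L$ contains an element $\le a_1$, and $y_{i+4}$ is at distance at most $2+8$ from it. By \eqref{e:step} again, $y_{i+4}\le a_{11}$.
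\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:height}]
For $k\ge0$ we restrict the map $z_k$ defined above to $\{h>k\}$. For $k<0$ we put $z_k\equiv o$. By Lemma~\ref{l:stable}, for $p\le x$ and $k\ge0$,
\begin{equation}\label{e:h}
h(p)>k\iff z_k(x)\text{ is defined and }z_k(x)\ll p ,
\end{equation}
and in that case $z_k(p)=z_k(x)$. Together with Lemma~\ref{l:convex}, this proves (b).

For (a), let $x$ be a common child and $b$ a common parent of $p$ and $q$. If $h(p),h(q)>k\ge 0$, then $z_k(p)=z_k(x)=z_k(q)$. If $h(p)>k+1\geq 1$, then $z_{k+1}(x)\ll p$. By Lemma~\ref{l:absorb}(a),
\[
z_k(x)\ll z_{k+1}(x)\le b\le q ,
\]
so $h(q)>k$ by \eqref{e:h}. Thus $h(q)\ge h(p)-1$, and (a) follows by symmetry.

For (c), let $z_k(p)$ be any mark of $p$, so that $0\le k\le h(p)$. Suppose that $w(z_k(p),p)>11(h(p)-k)$. Applying Lemma~\ref{l:progress} $h(p)-k$ times, we find that the mark $z_{h(p)}(p)$ is defined and is $\ll p$. This contradicts the definition of $h$. The case $k<0$ follows from the case of the mark $z_0(p)=o$.
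\end{proof}

\section{The general case}\label{s:general}

For an integer $r\ge1$ we put
\[
R=(2\kappa+4)r,\qquad s=10\kappa R .
\]
The next lemma is a variant of the usual brick-wall construction. It lets us cut along walls at the cost of one extra value. We will use it twice, first on a sphere and then on the whole Hasse graph.

\begin{lemma}\label{l:glue}
Let $Y$ be a graph, possibly disconnected, with path metric $\delta$. Let $g\colon Y\to\N$ change by at most $1$ along each edge, and let $0\leq N\le\kappa$. For $k\in\N$ put
\[
W_k=\{x\in Y: ks<g(x)\le ks+s/2\}.
\]
Suppose that $\psi_k\colon W_k\to V$ takes at most $N$ values on $W_k\cap B_{2R}(x)$, for all $k$ and all $x\in Y$. Then there is a map $\iota\colon Y\to\N$ with $|g(x)-s\iota(x)|\le s$ for all $x$, such that every ball $B$ of radius $r$ satisfies one of the following:
\begin{enumerate}[(i)]
\item $\iota$ is constant on $B$;
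\item $B\subseteq W_k$ for some $k$, and $x\mapsto(\psi_k(x),\iota(x))$ takes at most $N+1$ values on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k$. For $\lambda\in V$ and $x\in Y$ put
\[
t_\lambda(x)=\max\{0,\,R-\delta(x,\psi_k^{-1}(\lambda))\},\qquad \theta_\lambda(x)=\sum_{\mu\text{ before }\lambda}t_\mu(x),
\]
where ``before'' refers to the auxiliary linear order on $V$. At most $N$ terms of the sum are nonzero, so $0\le\theta_\lambda\le\kappa R$. Call $x\in W_k$ \emph{low} if
\[
g(x)\le ks+R+\theta_{\psi_k(x)}(x),
\]
and in that case put $\iota(x)=k$. Do this for every $k$. At all remaining points of $Y$, put $\iota(x)=\lceil g(x)/s\rceil$. Then $|g-s\iota|\le s$, and $\iota(x)=k$ whenever
\[
(k-1)s+(\kappa+1)R<g(x)\le ks+R .
\]

Suppose that $\iota$ is not constant on $B=B_r(x_0)$. The set $g(B)$ is an interval of integers of length at most $2r$. By the above, it meets $(ks+R,\,ks+(\kappa+1)R]$ for some $k$. Hence $B\subseteq W_k$, and $\iota$ takes only the values $k$ and $k+1$ on $B$.

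Call $\lambda$ \emph{split} if $\psi_k^{-1}(\lambda)\cap B$ contains both a low point and a point that is not low. It remains to show that at most one $\lambda$ is split. The functions $t_\mu$ are $1$-Lipschitz, and at most $\kappa$ of them are not identically zero on $B$. So $|\theta_\lambda(x)-\theta_\lambda(x_0)|\le\kappa r$ for $x\in B$. Consequently every split $\lambda$ satisfies
\[
|g(x_0)-ks-R-\theta_\lambda(x_0)|\le(\kappa+1)r .
\]
If $\lambda$ and $\lambda'$ are both split, with $\lambda$ before $\lambda'$, we obtain the contradiction
\[
2(\kappa+1)r\ge\theta_{\lambda'}(x_0)-\theta_\lambda(x_0)\ge t_\lambda(x_0)\ge R-r=(2\kappa+3)r .\qedhere
\]
\end{proof}

Let $\delta$ denote the path metric of the graph $(S_n,\sim)$. Note that $d\le2\delta$.

\begin{proposition}\label{p:sphere}
There is a constant $C_1=C_1(\kappa)\in\N$ with the following property. For all $n\ge 0$ and $r\ge1$, there is a map $c\colon S_n\to V$ that moves points by at most $C_1r$ in the metric $d$ and takes at most $\kappa$ values on every $\delta$-ball of radius $r$.
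\end{proposition}

\begin{proof}
In this proof all balls are $\delta$-balls in $S_n$. Let $\Phi=v_o^{2s}\colon S_n\to S_j$, where $j=\max\{0,n-4s\}$. By Lemma~\ref{l:flow}, $\Phi$ preserves $\simeq$, and
\begin{equation}\label{e:Phi}
\Phi(B_{2s}(x_0))\subseteq L_j(o,x_0)\qquad\text{for all }x_0\in S_n .
\end{equation}

\smallskip\noindent\emph{Step 1: the walls.}
The function $H=h\circ\Phi$ changes by at most $1$ along edges of $S_n$, by Proposition~\ref{p:height}(a). Put $A_k=\{x\in S_n:H(x)\ge ks\}$. For $x\in A_k\setminus A_{k+1}$ define
\[
g(x)=ks+\max\{0,\,s-\delta(x,A_{k+1})\}.
\]
Then $ks\le g(x)<(k+1)s$, so $|g-H|<s$. The function $g$ changes by at most $1$ along edges inside $A_k\setminus A_{k+1}$. Any other edge $xy$ has, say, $H(x)=ks-1$ and $H(y)=ks$, and then $g(x)=ks-1$ and $g(y)=ks$.

Define $W_k$ as in Lemma~\ref{l:glue}. Every $x\in W_k$ satisfies
\[
s/2\le\delta(x,A_{k+1})<s .
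\]
For such $x$, choose a shortest path $\gamma_x$ from $x$ to $A_{k+1}$. Let $x^*\in A_{k+1}$ be its endpoint, and put $\psi_k(x)=\Phi(x^*)$.

\smallskip\noindent\emph{Step 2: $\psi_k$ takes at most $\kappa-1$ values on $W_k\cap B_{2R}(x_0)$.}
Let $B=B_{2R}(x_0)$ and $K=\psi_k(W_k\cap B)$. We may assume that $K\neq\emptyset$. Since $4R<s/2$, the ball $B$ is disjoint from $A_{k+1}$. Put
\[
U=\Phi\Big(B\cup\bigcup_{x\in W_k\cap B}(\gamma_x\setminus\{x^*\})\Big).
\]
By \eqref{e:Phi}, both $U$ and $K$ lie in the level $L=L_j(o,x_0)$. The set $U$ is connected. We have $h<(k+1)s$ on $U$ and $h\ge(k+1)s$ on $K$. Every element of $K$ has a neighbour in $U$.

Two distinct nonadjacent elements of $K$ would be joined by an induced path with interior in $U$, contrary to Proposition~\ref{p:height}(b). So $K$ is a clique.

Choose $u\in U$ with as many neighbours in $K$ as possible, and suppose that $\lambda\in K$ is not adjacent to $u$. Let $u=u_0,\dots,u_m$ be a shortest path in $U$ from $u$ to a neighbour of $\lambda$. For a neighbour $\lambda'\in K$ of $u$, let $i$ be largest with $\lambda'\sim u_i$. If $i<m$, then $\lambda',u_i,\dots,u_m,\lambda$ is an induced cycle of length at least $4$, contrary to Lemma~\ref{l:chordal}. So $i=m$. Thus $u_m$ has more neighbours in $K$ than $u$ has, a contradiction.

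Therefore $K\cup\{u\}$ is a clique in $L$, and $|K|\le\kappa-1$ by Lemma~\ref{l:clique}.

\smallskip\noindent\emph{Step 3: the map $c$.}
Let $\iota$ be given by Lemma~\ref{l:glue} with $N=\kappa-1$. Put $\varphi(x)=\psi_k(x)$ if $x\in W_k$ for some $k$, and $\varphi(x)=\Phi(x)$ otherwise. In both cases $\varphi(x)=\Phi(x')$ for some $x'$ with $\delta(x,x')<s$.

For $k\in\N$ and $p\in S_j$ with $h(p)>(k-4)s$, put
\[
c_k(p)=v_z^{368s}(p),\qquad\text{where }z=z_{(k-4)s}(p).
\]
Fix $x_0\in S_n$, and let $k=\iota(x_0)$ and $A=\Phi(B_{2s}(x_0))$. Every $p\in A$ satisfies
\[
|h(p)-ks|\le|h(p)-H(x_0)|+|H(x_0)-g(x_0)|+|g(x_0)-ks|<4s .
\]
So $c_k$ is defined on $A$. Any two elements of $A$ are joined by a path of length at most $4s$ in $A$. By Proposition~\ref{p:height}(a) and (c), the map $z_{(k-4)s}$ has a constant value $z$ on $A$, and $w(z,p)<88s$ for all $p\in A$. Proposition~\ref{p:thin}, with $l=4s$ and $m=88s$, gives $|c_k(A)|\le\kappa$.

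Since $\varphi(B_r(x_0))\subseteq A$ for every $x_0$, the formula
\[
c(x)=c_{\iota(x)}(\varphi(x))
\]
defines a map on $S_n$. If $\iota$ is constant on $B_r(x_0)$, then $c(B_r(x_0))\subseteq c_k(A)$, which has at most $\kappa$ elements. Otherwise $B_r(x_0)$ lies in some $W_{k'}$. There $c$ is a function of the pair $(\psi_{k'},\iota)$, which takes at most $N+1=\kappa$ values on the ball. Finally, $c$ moves points by at most $2s+4s+736s$, so we may take $C_1=7420\,\kappa(2\kappa+4)$.
\end{proof}

From now on balls are taken in the metric $d$. Put $C_2=C_1+4$.

\begin{corollary}\label{c:slab}
For all integers $m\ge0$ and $\rho\ge1$ there is a map $c_{m,\rho}$ from the slab $\Sigma=\{x:m-\rho\le|x|\le m+\rho\}$ to $V$ that moves points by at most $C_2\rho$ and takes at most $\kappa$ values on $\Sigma\cap B_\rho(x_0)$, for every $x_0\in V$.
\end{corollary}

\begin{proof}
Let $n=\max\{0,m-3\rho\}$, and choose a parent $b(x)$ of each $x\neq o$. Define $\pi\colon\{x:|x|\ge n\}\to S_n$ by
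\[
\pi(x)=v_o^i(x)\ \text{ if }|x|=n+2i,\qquad \pi(x)=v_o^i(b(x))\ \text{ if }|x|=n+2i+1 .
\]
Let $y$ be a parent of $x$ with $|y|\ge n$. If $|x|-n$ is odd, then $b(x)\simeq y$. If it is even, then $v_o(x)\simeq b(y)$, as both are parents of $y$. In either case $\pi(x)\simeq\pi(y)$, by Lemma~\ref{l:flow}(a).

A ball of radius $\rho$ that meets $\Sigma$ lies in the domain of $\pi$. So $\pi$ maps it into a $\delta$-ball of radius $\rho$. Moreover, $\pi$ moves points of $\Sigma$ by at most $4\rho$. It remains to compose $\pi|_\Sigma$ with the map given by Proposition~\ref{p:sphere} for $r=\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:poset}]
Fix $r\ge1$. We apply Lemma~\ref{l:glue} to the Hasse graph, with $g(x)=|x|$ and $N=\kappa$, taking $\psi_k$ to be the restriction of $c_{ks,s}$ to $W_k$. The hypothesis holds because $2R\le s$. Let $\iota$ be the resulting map.

Put $\varphi(x)=\psi_k(x)$ if $x\in W_k$ for some $k$, and $\varphi(x)=x$ otherwise. Then $\varphi$ moves points by at most $C_2s$. Let $\rho=(C_2+1)s$. The rank of $\varphi(x)$ differs from $s\iota(x)$ by at most $\rho$, so we may define
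\[
c(x)=c_{s\iota(x),\rho}(\varphi(x)).
\]

Let $B=B_r(x_0)$. If $\iota$ is constant on $B$, then $c$ takes at most $\kappa$ values on $B$, since $\varphi(B)\subseteq B_\rho(x_0)$. Otherwise $B\subseteq W_k$ for some $k$. There $c$ is a function of $(\psi_k,\iota)$, so it takes at most $\kappa+1$ values on $B$. Finally, $c$ moves points by at most $C_2(C_2+2)s$, which is $r$ times a constant depending only on $\kappa$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The first assertion follows from Theorem~\ref{t:wm} and Lemma~\ref{l:examples}. Fix any vertex $o$. By Lemma~\ref{l:examples}, a vertex $x\neq o$ and its neighbours closer to $o$ span a simplex. So there are at most $\dim X$ such neighbours, which gives (1). These neighbours also form a level of $I(o,x)$. If the intervals are almost flat, this level is both a path and a clique, so it has at most two vertices. This gives (2).
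\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:groups}]
A systolic group is quasi-isometric to a systolic complex on which it acts cocompactly. Such a complex is finite-dimensional, so the Main Theorem applies. A finitely generated group of finite asymptotic dimension has Property~A \cite{HR}. Groups with finite graphical $C(6)$ presentations are systolic by \cite[Section 7]{OPry}, which extends the classical case \cite{Wi}. Artin groups of large type are systolic by \cite{HO}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:c3t6}]
By \cite[Sections 2.4, 2.5, and 4]{BCGO2}, each of these spaces embeds quasi-isometrically in a systolic complex that has almost flat intervals or is $2$-dimensional. Now apply the Main Theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:quadric}]
A quadric complex with a proper cocompact action has bounded degrees, so Theorem~\ref{t:wm} and Lemma~\ref{l:examples} apply to it. Hoda \cite{Ho} proved that every group with a finite classical $C(4)$--$T(4)$ presentation acts properly and cocompactly on a quadric complex.
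\end{proof}

\begin{remark}\label{r:sharp}
The triangulated plane has almost flat intervals and asymptotic dimension $2$, so part (2) of the Main Theorem is optimal. For every $n\geq 2$, Januszkiewicz and \'Swi\k{a}tkowski \cite[Section 19]{JS} constructed a compact orientable $n$-dimensional pseudomanifold with systolic universal cover $X$. It is aspherical, so its fundamental group has cohomological dimension $n$. For a group with a finite classifying space, the asymptotic dimension is at least the cohomological dimension \cite{Dr}. Hence $\ANdim X=n$. For $n=1$ the line is an example. So part (1) is optimal in every dimension, and no universal bound holds for all systolic groups.
\end{remark}

\section{Final remarks and open questions}\label{s:final}

The constant in the diameter bound depends only on $\kappa$. So the Main Theorem holds uniformly over all systolic complexes of a given dimension.

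For a particular group the number $\kappa$ may be larger than the true dimension. For example, the systolic complex attached to a $C(6)$ presentation can have large simplices even when the group has cohomological dimension $2$.

\begin{question}
Is the Assouad--Nagata dimension of a finitely presented classical $C(6)$ or $C(4)$--$T(4)$ group at most $2$?
\end{question}

We have not treated infinite classical $C(6)$ or $C(4)$--$T(4)$ presentations, nor graphical $C(4)$--$T(4)$ presentations. For finite presentations of the last kind, a proper cocompact action on a quadric complex is all that Corollary~\ref{c:quadric} needs. The question about $2$-dimensional CAT(0) groups \cite[Question 5.1]{BCGO2} is also not settled here.

Condition (H) is what makes levels chordal. It fails in a $3$-cube, so the proof does not reach spaces with flats of higher dimension.

\begin{question}
Does every weakly modular graph of bounded degree have finite Assouad--Nagata dimension?
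\end{question}

\end{document}
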